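\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\T}{\operatorname{T}}
\renewcommand{\S}{\operatorname{S}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\spa}{\operatorname{span}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\fk}{\mathfrak{k}}

\begin{document}

\title[A counterexample to the deformation problem]{A simply connected
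counterexample to the deformation problem for positive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

It is still unknown whether a closed simply connected manifold with
non-negative sectional curvature always admits positive curvature. The
classical approach to this question is to deform a given metric. The most
promising metrics to start from are those of {\it almost positive curvature},
for which all sectional curvatures are positive on an open set of full
measure. The {\it deformation problem}, which has accompanied the subject
since Gromoll and Meyer's work on an exotic sphere \cite{GM}, asks if such a
metric, or even a non-negatively curved one that is positive at a single
point, can be perturbed to have positive curvature.

Wilking \cite{Wi} showed that the answer is no for $\RP^3\times\RP^2$. There
the obstruction is Synge's theorem on the fundamental group, and the simply
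connected case was left open; see \cite{Zi}. Recent evidence points toward a
positive answer in that case. Brendle and Hung \cite{BH} deformed a Cheeger
metric on $\Sph^2\times\Sph^2$ to positive curvature although it has flat
planes at every point, and the same has been done on $\Sph^3\times\Sph^3$
\cite{GFL} and on several other products. Section 2 contains a summary.

\bigskip

The purpose of this paper is to show that the answer is no for simply
connected manifolds as well, even if the perturbation is only required to be
small in the Gromov--Hausdorff topology.

\begin{main}\label{A}
There is a real analytic metric of almost positive curvature on
$\Sph^5\times\Sph^7$ which is not a Gromov--Hausdorff limit of closed
positively curved $12$-manifolds. Given $\Lambda\geq1$, it can be chosen so
that, in addition, no positively curved metric is $\Lambda$-bi-Lipschitz
equivalent to it.
\end{main}

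The obstruction comes from circle orbifold fibrations. In odd dimensions
these are plentiful in positive curvature: Florit and Ziller \cite{FZ} found
them on every Eschenburg space. In even dimensions they do not exist, since by
Berger's theorem \cite{Be} every Killing field has a zero. We will see that
Berger's theorem is stable as soon as the orbits are short, without any
control on the curvature or on the symmetries of the nearby manifold.

To state this, call a map $f\colon N\to X$ between metric spaces a
{\it $(\Lambda,\delta)$-quasi-isometry} if every point of $X$ is within
distance $\delta$ of $f(N)$ and
$$
\Lambda^{-1}d(y,y')-\delta\leq d(f(y),f(y'))\leq\Lambda\, d(y,y')+\delta,
\ \ \ \ y,y'\in N.
$$
This includes both $\Lambda$-bi-Lipschitz equivalences and Gromov--Hausdorff
approximations.

\begin{main}\label{B}
Let $\S^1$ act isometrically and without fixed points on a closed Riemannian
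manifold $(X,g)$, and let $g_t$ be the Cheeger deformation that shrinks the
orbits. For every $\Lambda\geq1$ and all sufficiently large $t$ there is
$\delta>0$ such that no closed even-dimensional manifold of positive
curvature admits a $(\Lambda,\delta)$-quasi-isometry to $(X,g_t)$.
\end{main}

Cheeger deformations preserve both non-negative and almost positive
curvature. Applying Theorem \ref{B} to $\Sph^3\times\Sph^{2k+1}$, $k\geq1$, we
get simply connected non-negatively curved manifolds in every even dimension
at least $6$ which cannot be approximated by positively curved manifolds of
that dimension. In particular, on $\Sph^3\times\Sph^3$ positively curved
metrics exist, but they are not dense among the non-negatively curved ones.

For Theorem \ref{A} we need an even-dimensional example that has such a circle
action and is positively curved almost everywhere. It is provided by the next
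result.

\begin{main}\label{C}
The manifold $\Sph^5\times\Sph^7$ carries a real analytic metric of almost
positive curvature on which a $2$-torus acts freely and isometrically. Hence
every group $\Z_a\times\Z_b$, $a,b\geq1$, is the fundamental group of a closed
orientable $12$-manifold of almost positive curvature.
\end{main}

Rong's conjecture \cite{Ro} predicts that, in positive curvature, the
fundamental group has a cyclic subgroup whose index is bounded in terms of the
dimension. By Theorem \ref{C} the analogous statement is false in almost
positive curvature.

The argument behind Theorem \ref{B} also restricts the way in which positively
curved manifolds collapse.

\begin{main}\label{D}
Let $N_i$ be closed orientable positively curved manifolds of a fixed even
dimension $n$ which converge in the Gromov--Hausdorff topology to a closed
Riemannian manifold $X$. Then, for large $i$, the fibers of Yamaguchi's
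fibration $N_i\to X$ are simply connected. In particular, $\dim X\neq n-1$.
\end{main}

This fails in odd dimensions, and also in non-negative curvature, as one sees
by shrinking the Hopf fibers of $\Sph^3$ and of $\Sph^3\times\Sph^3$.

We stress that our obstruction concerns metrics and not diffeomorphism types.
We do not decide whether $\Sph^5\times\Sph^7$ admits some other metric of
positive curvature, and the question in the first sentence of this paper
remains open.

\section{Preliminaries}

All manifolds are connected. We first recall Cheeger's construction
\cite{Ch}. It is convenient to describe planes by pairs of covectors, so for
$\alpha,\beta\in T^*_xM$ we write
$$
k_g(\alpha,\beta)=g(R(\alpha^\sharp,\beta^\sharp)\beta^\sharp,\alpha^\sharp)
$$
for the unnormalized curvature of the dual plane.

Let a compact Lie group $K$, with a biinvariant metric $Q$, act isometrically
on $(M,g)$. The moment map $\mu\colon T^*M\to\fk$ is defined by
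$Q(\mu(\alpha),Z)=\alpha(Z^*)$, where $Z^*$ is the action field of $Z\in\fk$.
It does not depend on $g$. For $t>0$, the {\it Cheeger deformation} $g_t$ is
the metric whose norm on covectors is
\begin{equation}\label{co}
|\alpha|^2_{g_t}=|\alpha|^2_g+t\,|\mu(\alpha)|^2 .
\end{equation}
Equivalently, $(x,k)\mapsto k^{-1}x$ is a Riemannian submersion from
$(M\times K,g+t^{-1}Q)$ onto $(M,g_t)$. The $g_t$-dual of $\alpha$ has
horizontal lift $(\alpha^\sharp,-t\mu(\alpha))$ at $(x,e)$, and hence O'Neill's
formula gives
\begin{equation}\label{ch}
k_{g_t}(\alpha,\beta)\ \geq\ k_g(\alpha,\beta)
+\tfrac14\,t^3\,|[\mu(\alpha),\mu(\beta)]|^2 .
\end{equation}
Thus non-negative and almost positive curvature are preserved. By \eqref{co},
$g_t$ is analytic if $g$ is. It is invariant under $K$, and under every
isometry of $g$ that commutes with $K$.

Suppose that $K=\S^1$ has length $2\pi$ and action field $\xi$. Then $g_t$
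agrees with $g$ on $\xi^\perp$, this space does not change, and
$|\xi|^2_{g_t}=|\xi|_g^2/(1+t|\xi|_g^2)$. So the distance on $M/\S^1$ is
independent of $t$, while all orbits have length at most $2\pi/\sqrt t$.

\medskip

Next we put Synge's lemma \cite{Sy} in a form that only involves the distance
function. For a metric space $N$ and $m\geq2$, we call
$y=(y_1,\dots,y_m)\in N^m$ a {\it polygon}, with indices taken mod $m$, and set
$$
\|y\|=\Big(m\sum_{i=1}^m d(y_i,y_{i+1})^2\Big)^{1/2}.
$$
The polygon is {\it constant} if $\|y\|=0$. Observe that $\|y\|$ is at least
the sum of the sides, and that each side is at most $\|y\|/\sqrt m$. We give
$N^m$ the maximum metric.

\begin{lem}\label{synge}
If $N$ is closed, orientable, even-dimensional and positively curved, then for
every $m\geq2$ all local minima of $\|\cdot\|$ on $N^m$ are constant polygons.
\end{lem}

\begin{proof}
Let $y$ be a local minimum. Choose $c\colon\R/\Z\to N$ with $c(i/m)=y_i$,
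which is a minimizing geodesic of constant speed between consecutive vertices.
Then $\int|c'|^2=\|y\|^2$. If $c_s$ is a piecewise smooth variation of $c$ and
$y^s$ is the polygon with vertices $c_s(i/m)$, then for small $s$
$$
\int|c_s'|^2\ \geq\ \|y^s\|^2\ \geq\ \|y\|^2=\int|c'|^2 .
$$
Hence $c$ is a closed geodesic whose index form is non-negative. Assume that it
is not constant. Parallel transport around $c$ preserves the orientation of the
odd-dimensional normal space, so there is a closed parallel unit normal field
$V$. The index form on $V$ equals $-\int g(R(V,c')c',V)<0$, a contradiction.
\end{proof}

What matters for us is that $m$ need not be large in terms of the injectivity
radius of $N$. We will choose it in terms of the limit space alone.

\section{Known deformations and obstructions}

In this section we place our results among the earlier ones and indicate what
we borrow from them.

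\smallskip

1. In some related settings there is no obstruction. Non-negative Ricci
curvature that is positive at one point can be made positive (\cite{Au},
\cite{Eh}). On a closed simply connected $3$-manifold, the Ricci flow
immediately turns non-negative curvature into positive curvature (\cite{Ha}).

\smallskip

2. Almost positively curved manifolds were found by Petersen and Wilhelm
\cite{PW}, Wilking \cite{Wi}, Eschenburg and Kerin \cite{EK} and Kerin
\cite{Ke}, among others. Wilking's examples include manifolds that violate
Synge's theorem, and further ones were given by Gao and Liu \cite{GL}. This
gives no information on their universal covers, where a deformation need not
respect the deck group.

The metric in Theorem \ref{C} is built by the method of \cite{Es}, \cite{Wi}
and \cite{Ke}, that is, by Cheeger deformations along a chain of subgroups.
Products of two spheres on which a simple group acts transitively already play
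a role in \cite{Wi} and \cite{Ke}. We use the transitive action of $\SU(4)$ on
$\Sph^5\times\Sph^7$.

\smallskip

3. For product metrics, formal obstructions to a deformation go back to
\cite{Be} and \cite{BDS}. Burago and Qiu \cite{BQ} proved a local rigidity
theorem for products of two metrics on $\Sph^2$ without Killing fields. They
also showed that the round product is a smooth limit of positively curved
metrics. All these product metrics have flat planes at every point.

\smallskip

4. Klingenberg \cite{Kl} deduced from Synge's lemma that a closed orientable
even-dimensional manifold with $0<\sec\leq1$ has injectivity radius at least
$\pi$. This excludes $C^2$-small deformations of metrics that are sufficiently
collapsed with bounded curvature, and it is the model for Theorems \ref{B} and
\ref{D}. In our situation there is no upper curvature bound and the topology of
the approximating manifolds is arbitrary. Lemma \ref{synge} replaces the
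injectivity radius estimate.

\section{Short circle orbits}

Let $\S^1$ act on $X$ as in Theorem \ref{B}. We say that a subset of $X$, or a
loop in $X$, has {\it width} at most $\rho$ if its image in $X/\S^1$ has
diameter at most $\rho$. This notion does not depend on $t$, and a loop of
$g_t$-length at most $\rho$ has width at most $\rho$.

\begin{lem}\label{ess}
There are $\rho>0$ and a division of the loops of width at most $\rho$ into
{\rm essential} and {\rm inessential} ones such that:
\begin{itemize}
\item[$(a)$] the division is locally constant in the uniform topology;
\item[$(b)$] constant loops are inessential;
\item[$(c)$] the loops $z\mapsto z^2\cdot x$, $z\in\S^1$, are essential.
\end{itemize}
\end{lem}

\begin{proof}
By a {\it tube} we mean an invariant open tubular neighborhood of an orbit.
Since there are no fixed points, a tube has the form $\S^1\times_\Gamma D$,
where $D$ is a ball and $\Gamma$ is finite. Its fundamental group is $\Z$, and
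each loop $z\mapsto z\cdot x$ in it represents a nonzero element. Therefore an
inclusion of one tube in another is injective on fundamental groups.

Cover $X$ by finitely many tubes $U_i$, and choose $\lambda>0$ such that every
set of width at most $\lambda$ lies in some $U_i$. Cover $X$ again by finitely
many tubes $V_j$ of width at most $\lambda/2$, and choose $\rho>0$ such that
every set of width at most $\rho$ lies in some $V_j$. Call a loop of width at
most $\rho$ essential if it is not contractible in a tube $V_j$ containing it.
If it lies in both $V_j$ and $V_k$, then $V_j\cup V_k$ is contained in some
$U_i$. By the above injectivity, the definition does not depend on $j$. The
three properties follow at once.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Take $\rho$ from Lemma \ref{ess} and set $\ell=\rho/(8\Lambda^2)$. Let $t$ be
so large that all orbits have $g_t$-length at most $\ell$. From now on $X$
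carries the metric $g_t$. Fix an even $m$ with $\rho/\sqrt m<\inj X$, and
consider the compact set
$$
\mathcal K=\{x\in X^m:\|x\|\leq\rho\}.
$$
Consecutive vertices of $x\in\mathcal K$ are joined by unique minimizing
geodesics. These form a loop $c_x$ of length at most $\rho$ that depends
continuously on $x$. By Lemma \ref{ess}, $\mathcal K$ is the disjoint union of
two compact sets $\mathcal K_0$ and $\mathcal K_1$, on which $c_x$ is
inessential and essential, respectively. The constant polygons lie in
$\mathcal K_0$.

Let $x^0$ consist of $m$ equally spaced points on a loop $z\mapsto z^2\cdot x$.
Then $x^0_{i+m/2}=x^0_i$ and all sides are at most $2\ell/m$, so that
$x^0\in\mathcal K$. Each of the $m$ arcs can be deformed to the minimizing
geodesic with the same endpoints without increasing its length. Hence
$x^0\in\mathcal K_1$. Let $r>0$ be the distance between $\mathcal K_0$ and
$\mathcal K_1$, and choose $\delta>0$ with
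\begin{equation}\label{delta}
\delta<r,\ \ \ \ 3m\delta<\rho/(4\Lambda^2).
\end{equation}

Suppose now that $N$ is closed, even-dimensional and positively curved, and
that $f\colon N\to X$ is a $(\Lambda,\delta)$-quasi-isometry. Let $\hat N$ be
$N$ if $N$ is orientable, and its orientable double cover otherwise. The
composition $\hat f\colon\hat N\to N\to X$ still satisfies
\begin{equation}\label{up}
d(\hat f(y),\hat f(y'))\leq\Lambda\,d(y,y')+\delta .
\end{equation}
Applying $\hat f$ to each vertex of a polygon, we get
$\|\hat f(y)\|\leq\Lambda\|y\|+m\delta$. By \eqref{delta}, $\hat f$ therefore
maps the compact set
$$
\mathcal L=\{y\in\hat N^m:\|y\|\leq\rho/(2\Lambda)\}
$$
into $\mathcal K$. The map $\hat f$ need not be continuous. However, by
\eqref{up}, two elements of $\mathcal L$ at distance less than
$(r-\delta)/\Lambda$ are sent to the same $\mathcal K_j$. Thus
$$
\mathcal L_1=\{y\in\mathcal L:\hat f(y)\in\mathcal K_1\}
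$$
is open and closed in $\mathcal L$, and it contains no constant polygon.

We claim that $\mathcal L_1$ contains a polygon $\hat y$ with
$\|\hat y\|<\rho/(2\Lambda)$. Choose $y_i\in N$ with
$d(f(y_i),x_i^0)\leq\delta$ and $y_{i+m/2}=y_i$. Then
$$
d(y_i,y_{i+1})\leq\Lambda\,(2\ell/m+3\delta).
$$
Joining these points by minimizing geodesics, in the same way on both halves,
we obtain a loop in $N$ traversed twice. It lifts to a closed loop in $\hat N$,
whose vertices form a polygon $\hat y$ with
$$
\|\hat y\|\leq\Lambda\,(2\ell+3m\delta)<\rho/(2\Lambda).
$$
Since $\hat f(\hat y)\in\mathcal K$ is within distance $\delta<r$ of $x^0$, it
belongs to $\mathcal K_1$. This proves the claim.

The function $\|\cdot\|$ attains its minimum on $\mathcal L_1$, and the minimal
value is less than $\rho/(2\Lambda)$. As $\mathcal L_1$ is open in
$\mathcal L$, we have found a non-constant local minimum of $\|\cdot\|$ on
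$\hat N^m$. This contradicts Lemma \ref{synge}.
\end{proof}

\medskip

For Theorem \ref{D}, recall Yamaguchi's fibration theorem \cite{Ya}. If closed
$n$-manifolds $N_i$ with $\sec\geq-1$ converge to a closed Riemannian manifold
$X$, then for large $i$ there are fiber bundle maps $f_i\colon N_i\to X$ which
are $(1,\delta_i)$-quasi-isometries, with $\delta_i\to0$. So it suffices to
prove the following.

\begin{prop}\label{fib}
Let $N$ be closed, orientable, even-dimensional and positively curved. Let
$f\colon N\to X$ be a smooth fiber bundle and a $(1,\delta)$-quasi-isometry,
where $0<12\delta<\inj X$. Then the fibers of $f$ are simply connected.
\end{prop}

\begin{proof}
If a loop $c$ in $N$ has length at most $4\delta$, then $f\circ c$ lies in an
open ball $B$ of radius $4\delta$. Call $c$ {\it trivial} if it is contractible
in $f^{-1}(B)$. Two such balls that meet lie in a ball of radius $12\delta$,
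and the bundle is trivial over all of these balls. Hence the definition does
not depend on $B$, and triviality is a locally constant property.

Every loop of length at most $3\delta$ is trivial. To see this, choose $m$ with
$4\delta/\sqrt m<\inj N$. The polygons $y\in N^m$ with $\|y\|\leq4\delta$ whose
geodesic loop is non-trivial form an open and closed subset of
$\{\|y\|\leq4\delta\}$. A non-trivial loop of length at most $3\delta$,
subdivided into $m$ equal arcs, would give an element of this subset with
$\|y\|\leq3\delta$. Minimizing $\|\cdot\|$ over the subset would then
contradict Lemma \ref{synge}.

Now let $F$ be the fiber through $y\in N$, and $B$ the ball of radius $4\delta$
around $f(y)$. Every point of $F$ is joined to $y$ by a geodesic in $N$ of
length at most $\delta$. This geodesic lies in $f^{-1}(B)\cong B\times F$, so
$F$ is connected. Subdivide a smooth loop in $F$ based at $y$ into arcs of
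length at most $\delta$, and join the division points to $y$ by such geodesics.
This expresses the loop, up to homotopy in $f^{-1}(B)$, as a product of loops
of length at most $3\delta$. They are all trivial, and hence $\pi_1(F)=0$.
\end{proof}

\section{Almost positive curvature on $\Sph^5\times\Sph^7$}

We regard $\Sph^7$ as the unit sphere in $\C^4$, and $\Sph^5=\SU(4)/\Sp(2)$ as
the set of $\SU(4)$-conjugates $J$ of the standard quaternionic structure on
$\C^4$. Each $J$ is an antilinear isometry with $J^2=-\Id$. The diagonal action
of $\SU(4)$ on
$$
M=\Sph^5\times\Sph^7
$$
is transitive, since $\Sp(2)$ is transitive on $\Sph^7$. Let $\SU(3)$ be the
stabilizer of $e_1$, and $\SU(2)$ the stabilizer of $e_1$ and $e_2$. Starting
with the product $g^0$ of the round metrics, we perform three Cheeger
deformations, first along $\SU(4)$, then along $\SU(3)$, and finally along
$\SU(2)$. The parameters are arbitrary. The result is an analytic metric $g$
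with non-negative curvature.

\medskip

We first determine the moment maps. We identify $\mathfrak{su}(4)$ with the
traceless Hermitian matrices via $H\mapsto iH$, and ignore nonzero constant
factors.

The moment map identifies $T^*_J\Sph^5$ with the orthogonal complement of the
isotropy algebra. This is the $5$-dimensional space of traceless Hermitian
matrices that commute with $J$. Their eigenspaces are $J$-invariant, so every
nonzero element is a multiple of a reflection
\begin{equation}\label{Arefl}
A=\Id_\Pi\oplus(-\Id_{\Pi^\perp}),\ \ \ \ J\Pi=\Pi,\ \ \dim_\C\Pi=2.
\end{equation}
These reflections form a $4$-sphere.

A covector at $q\in\Sph^7$ is represented by a vector $iv$ with $q^*v\in\R$.
Its value on the action field of $iH$ is $\frac12\tr(HB)$, where
\begin{equation}\label{Bform}
B=qv^*+vq^*.
\end{equation}
So its moment is the traceless part of $B$. If $v\neq0$, then $B$ either has
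rank one, or has rank two with eigenvalues of opposite signs. In both cases $q$
lies in the image of $B$, and $u^*Bu=0$ for all $u\perp q$.

The moments for $\SU(3)$ and $\SU(2)$ are the traceless parts of the
compressions of $A$ and $B$ to $e_1^\perp$ and to $\{e_1,e_2\}^\perp$. Here the
compression to a subspace $V$ is the restriction to $V$ followed by the
orthogonal projection onto $V$.

Let $\mathcal F$ be the $10$-dimensional manifold of flags, that is, of pairs
$(L_1,L_2)$ of orthogonal complex lines in $\C^4$. We say that a flag is
{\it bad} for $(J,q)\in M$ if there are $A$ as in \eqref{Arefl} and $B\neq0$ as
in \eqref{Bform} such that
\begin{equation}\label{comm}
[A,B]=0,\ \ \ \ [A',B']=0,\ \ \ \ [A'',B'']=0,
\end{equation}
where $'$ and $''$ denote the compressions to $L_1^\perp$ and to
$(L_1\oplus L_2)^\perp$.

\begin{lem}\label{zero}
If $g$ has a plane of zero curvature at $(J,q)$, then the standard flag
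$(\C e_1,\C e_2)$ is bad for $(J,q)$.
\end{lem}

\begin{proof}
Let $\alpha,\beta$ be independent covectors with $k_g(\alpha,\beta)=0$. Applying
\eqref{ch} three times, we see that $k_{g^0}(\alpha,\beta)=0$, and that the
moments of $\alpha$ and $\beta$ commute for each of the three groups. Since
both factors of $g^0$ have positive curvature, we can change the basis of the
plane so that $\alpha\in T^*_J\Sph^5$ and $\beta\in T^*_q\Sph^7$. Multiples of
the identity do not affect commutators, and \eqref{comm} follows.
\end{proof}

The conditions \eqref{comm} have a simple meaning in plane geometry. If $A$ and
$B$ are commuting Hermitian matrices, choose a common orthonormal eigenbasis
$u_k$. Let $P_k\in\R^2$ be the pair of eigenvalues of $A$ and $B$ on $u_k$. We
call the $P_k$ the {\it joint eigenvalues}.

\begin{lem}\label{line}
If the compressions of $A$ and $B$ to the orthogonal complement of a complex
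line $L$ also commute, then there is an affine line $\lambda\subset\R^2$ with
$$
L\subset\spa\{u_k:P_k\in\lambda\}.
$$
In particular, for $3\times3$ matrices whose three joint eigenvalues are not
collinear, the set of such lines $L$ has real dimension at most $2$.
\end{lem}

\begin{proof}
With respect to the splitting $L^\perp\oplus L$, write
$$
A=\begin{pmatrix}A'&a\\ a^*&a_0\end{pmatrix},\ \ \ \
B=\begin{pmatrix}B'&b\\ b^*&b_0\end{pmatrix}.
$$
The upper left block of $[A,B]$ is $[A',B']+ab^*-ba^*$. Hence $ab^*=ba^*$,
which implies that $sa+s'b=0$ for some $(s,s')\in\R^2\setminus\{0\}$. Thus $L$
lies in an eigenspace of $sA+s'B$, and such an eigenspace is spanned by the
$u_k$ whose $P_k$ lie on an affine line. In the last assertion, $L$ belongs to
one of three complex projective lines.
\end{proof}

All the sets that appear below are semialgebraic. We use the standard facts
that a projection does not increase their dimension, and that the dimension of
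a family is at most that of its base plus the largest dimension of a fiber
(\cite{BCR}).

\begin{prop}\label{count}
For each $(J,q)\in M$, the set of bad flags has dimension at most $9$.
\end{prop}

\begin{proof}
Let $A$ and $B$ be as in the definition, with $B$ taken up to a real factor.
Since they commute, $B=B_+\oplus B_-$ on $\Pi\oplus\Pi^\perp$. We distinguish
two cases. In each we estimate the dimension of the set of pairs $(A,B)$, and
then that of the set of flags satisfying \eqref{comm} for a fixed pair.

\smallskip

{\it Case 1: Both $B_+$ and $B_-$ are nonzero.}
Then both have rank one. Write $q=q_++q_-$ accordingly. Since $q$ is in the
image of $B$, the vector $q_\pm$ is in the image of $B_\pm$. It is nonzero, as
otherwise that image would be orthogonal to $q$, whereas $u^*Bu=0$ on $q^\perp$.
So $B=b_+q_+q_+^*+b_-q_-q_-^*$. Evaluating on
$u=|q_-|^2q_+-|q_+|^2q_-\in q^\perp$ gives $b_-=-b_+$. Therefore $A$ determines
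$B$, and these pairs form a set of dimension at most $4$.

Fix such a pair. Its joint eigenvalues are
$$
(1,\beta_1),\ \ (1,0),\ \ (-1,\beta_2),\ \ (-1,0),\ \ \ \ \ \ \beta_1\beta_2\neq0,
$$
and no three of them are collinear. By Lemma \ref{line},
$L_1=\C(cu_j+su_k)$ for some $j\neq k$ and some $c,s\in\C$ with
$|c|^2+|s|^2=1$. This leaves a $2$-dimensional set of lines $L_1$. Let $u_l$
and $u_n$ be the two remaining eigenvectors. Then $A'$ and $B'$ are diagonal in
the basis $\bar su_j-\bar cu_k,\ u_l,\ u_n$ of $L_1^\perp$, with joint
eigenvalues
$$
|s|^2P_j+|c|^2P_k,\ \ \ P_l,\ \ \ P_n .
$$
The lines $P_jP_k$ and $P_lP_n$ are distinct, so these three points are
collinear for at most one value of $|c|$.

If they are not collinear, then by Lemma \ref{line} applied to $A',B'$, the line
$L_2$ is confined to a set of dimension $2$. This gives a set of flags of
dimension at most $2+2$. If they are collinear, then $L_1$ is confined to a set
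of dimension at most $1$, and $L_2\subset L_1^\perp$ varies in a complex
projective plane. This gives dimension at most $1+4$. Altogether, the bad flags
of Case 1 form a set of dimension at most $4+5=9$.

\smallskip

{\it Case 2: One of $B_+$, $B_-$ vanishes.}
Replacing $A$ by $-A$ if necessary, we assume that $B_-=0$. Then $q\in\Pi$, and
hence $\Pi=\spa\{q,Jq\}$ is determined. Moreover, $v\in\Pi$ and $q^*v\in\R$. So
these pairs form a set of dimension $2$.

Fix such a pair. Its joint eigenvalues are
$$
P_1=(1,\beta_1),\ \ \ P_2=(1,\beta_2),\ \ \ P_3=P_4=(-1,0),\ \ \ \ \ \
\beta_1\neq\beta_2 .
$$
By Lemma \ref{line}, either $L_1\subset\Pi$, or $L_1=\C(cu_j+su)$ with
$j\in\{1,2\}$, a unit vector $u\in\Pi^\perp$, $|c|^2+|s|^2=1$ and $s\neq0$. The
first possibility gives a set of flags of dimension at most $2+4$. In the
second, $L_1$ varies in a set of dimension $4$, and the joint eigenvalues of
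$A',B'$ are
$$
|s|^2P_j+|c|^2P_3,\ \ \ P_{3-j},\ \ \ P_3 .
$$
They are not collinear, since $s\neq0$. Thus $L_2$ is confined to a set of
dimension $2$, and we get dimension at most $4+2$. Altogether, the bad flags of
Case 2 form a set of dimension at most $2+6=8$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Let $Z\subset M$ be the set of points at which $g$ has a plane of zero
curvature. It is closed. Fix $x\in M$, and let $h\in\SU(4)$ be such that
$h^{-1}x\in Z$. By Lemma \ref{zero} and the equivariance of \eqref{comm}, the
flag $(\C he_1,\C he_2)$ is bad for $x$. By Proposition \ref{count}, the bad
flags have measure zero in $\mathcal F$. Since $\SU(4)$ acts transitively on
both $\mathcal F$ and $M$, the set of such $h$ has measure zero in $\SU(4)$,
and therefore $Z$ has measure zero in $M$. So $g$ has almost positive
curvature.

Scalar multiplication by $z\in\S^1$ on the factor $\Sph^7$ preserves $g^0$ and
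commutes with $\SU(4)$. The elements
$$
D(w)=\diag(\overline w^{\,3},w,w,w)\in\SU(4),\ \ \ \ w\in\S^1,
$$
commute with $\SU(3)$. Hence both circles act isometrically on $(M,g)$, and
together they define an action of the torus
$\T^2=(\S^1\times\S^1)/\{\pm(1,1)\}$.

Assume that $(z,w)$ fixes $(J,q)$. Then $D(w)$ commutes with $J$, so its
eigenvalues, counted with multiplicity, are invariant under complex
conjugation. Since $w$ has multiplicity at least three, we get $w=\pm1$ and
$D(w)=w\Id$. Now $zwq=q$ gives $z=w$. Therefore $\T^2$ acts freely. The
quotients of $M$ by the subgroups $\Z_a\times\Z_b\subset\T^2$ are almost
positively curved, and they are orientable because $\T^2$ is connected.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Let $g_t$ be the Cheeger deformation of $g$ along the Hopf circle of $\Sph^7$.
It is analytic, and it has almost positive curvature by \eqref{ch}. Given
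$\Lambda\geq1$, choose $t$ and $\delta$ as in Theorem \ref{B}. A
$\Lambda$-bi-Lipschitz equivalence is a $(\Lambda,\delta)$-quasi-isometry, and
every closed manifold that is sufficiently close to $(M,g_t)$ in the
Gromov--Hausdorff topology admits a $(1,\delta)$-quasi-isometry to it. Both
assertions now follow from Theorem \ref{B}.
\end{proof}

\begin{rem*}
The quotients in Theorem \ref{C} with $ab>1$ admit no positively curved metric,
by Synge's theorem. The proof of Theorem \ref{A} can be seen as a local version
of this fact. A short Hopf orbit is contractible in $\Sph^5\times\Sph^7$, but
not through short loops, and this property is inherited by every nearby space.
\end{rem*}

\end{document}
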